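\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Cluster complexes via entropy at positive points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
To every skew-symmetrizable cluster algebra, of finite or infinite type, and
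to every positive point, we attach an explicit generalized associahedron. It
is a convex set with one facet for each cluster variable and one simple vertex
for each cluster, and its edges at these vertices are the mutations. The
inequalities come from the Shannon entropy of Laurent expansions, and the
vertices are differentials of sums of Rogers dilogarithms. We deduce that
Conjecture 7.10 of Fomin and Zelevinsky remains true when the $\bg$-vector is
replaced by the mean exponent at any positive point, and that the uniqueness
half of the earthquake theorem holds for all cluster algebras. Finally, we show
that the dilogarithm identity attached to a period is the equality case of an
inequality valid for every sequence of mutations. This gives a criterion for
periodicity which involves only the colours of the mutations.
\end{abstract}

\maketitle
\tableofcontents

%==========================================================================
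\section{Introduction}

In \cite{FZ07}, S.~Fomin and A.~Zelevinsky attached to each cluster monomial a
$\bg$-vector and an $F$-polynomial. They conjectured that a cluster monomial is
determined by its $\bg$-vector, and that the $\bg$-vectors of a cluster form a
basis (Conjecture 7.10). For skew-symmetric cluster algebras, this was proved in
\cite{DWZ10}, \cite{Nag13} and \cite{Pla11}. In the last of these papers, it is
deduced from the fact that a rigid object of the cluster category is determined
by its index. The general case is due to M.~Gross, P.~Hacking, S.~Keel and
M.~Kontsevich \cite{GHKK18}.

The $\bg$-vector retains a single term of a Laurent expansion, the one which
dominates when the coefficients tend to zero. At a positive point, however, the
terms of the expansion define a probability distribution. The subject of this
paper is the mean and the entropy of this distribution. We use them to prove the
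following statements for all skew-symmetrizable cluster algebras.
\begin{description}
 \item[(A)] At each positive point, the exchange graph is realized by simple
 vertices and edges of a convex set, defined by one explicit inequality per
 cluster variable. Up to translation, this set does not depend on the initial
 seed (Theorem \ref{theo::poly}).
 \item[(B)] A cluster monomial is determined by its mean exponent at any one
 positive point (Corollary \ref{coro::mean}).
 \item[(C)] Two positive points are joined by at most one earthquake
 (Theorem \ref{theo::quake}).
 \item[(D)] The signed sum of Rogers dilogarithms along any sequence of
 mutations is non-negative, and it vanishes at some point only if the sequence
 returns to the initial cluster (Theorem \ref{theo::dilog}).
\end{description}
Here is a purely combinatorial consequence of (D). Apply one sequence of
mutations to a quiver and to its opposite. Then the steps which are green for
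both are at least as numerous as those which are red for both, with equality
exactly when the sequence returns to the initial cluster
(Corollary \ref{coro::colours}).

Earlier work on these questions includes
\begin{itemize}
 \item the polytopal realizations of finite type cluster complexes by
 F.~Chapoton, S.~Fomin and A.~Zelevinsky \cite{CFZ02}, and of all finite type
 $\bg$-vector fans by C.~Hohlweg, V.~Pilaud and S.~Stella \cite{HPS18}, see also
 \cite{PPPP23};
 \item the proof by A.~Hubery \cite{Hub11} that the cluster complex of a
 hereditary algebra is an abstract polytope;
 \item the proof by J.~Fei \cite{Fei23} that finitely many cones of the
 $\bg$-vector fan of a finite-dimensional algebra are always normal cones of one
 Newton polytope (this realization depends on the initial seed);
 \item the earthquake theorem for cluster algebras of finite type of T.~Asaka,
 T.~Ishibashi and S.~Kano \cite{AIK24}, modelled on that of W.~Thurston
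 \cite{Thu86a};
 \item the dilogarithm identities attached to periods by T.~Nakanishi
 \cite{Nak11}, see also \cite{FG09} and \cite{GNR17};
 \item the asymptotic sign-coherence conjecture of M.~Gekhtman and T.~Nakanishi
 \cite{GN22}, of which Corollary \ref{coro::sign} proves a quantitative variant
 for green sequences.
\end{itemize}

Our key tool is the entropy formula of Theorem \ref{theo::entropy}. It expresses
the derivatives of a sum of dilogarithms as differences of entropies, and its
useful consequences all come from the positivity theorem of \cite{LS15} and
\cite{GHKK18}. Three of the ideas behind it come from elsewhere. The Euler
vector fields of section \ref{sect::euler} imitate the stretch vector fields of
\cite{Thu86b}. The Rogers dilogarithm was tied to the Hamiltonian description of
mutations in \cite{GNR17}. Entropy was recognized as an infinitesimal
dilogarithm by J.-L.~Cathelineau \cite{Cat88} and M.~Kontsevich.

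Let us also say what is not proved. The main question left by the categorical
approach is whether all rigid objects are reachable when there is a reddening
sequence, and we do not settle it. Corollary \ref{coro::descent} gives a
strictly decreasing descent towards any prescribed cluster, but we do not know
how to make it terminate outside of finite type. In infinite type, we describe
only those faces of our convex set which contain a cluster, and we do not claim
that earthquakes always exist.

%==========================================================================
\section{Recollections}

\subsection{Background on cluster algebras}
Our notation is that of \cite{FZ07}. We put $[b]_+=\max(b,0)$.

\subsubsection{Seeds}
Let $B=(b_{ij})$ be an integer $(n\times n)$-matrix, and let $d_1,\ldots,d_n$ be
positive integers such that $d_ib_{ij}=-d_jb_{ji}$ for all $i,j$. Let $\bT_n$ be
the $n$-regular tree, with a base vertex $t_0$. We work in the cluster algebra
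with principal coefficients at $t_0$. Thus each vertex $t$ carries an extended
cluster $\bx_t=(x_{1;t},\ldots,x_{2n;t})$, whose last $n$ entries are frozen,
and a $(2n\times n)$-matrix $(b_{ij}^t)$. These matrices all have rank $n$
\cite[Lemma 3.2]{BFZ05}, and their upper halves are skew-symmetrized by the
$d_i$. If $t'=\mu_k(t)$ is joined to $t$ by the edge labelled $k$, then
$x_{i;t'}=x_{i;t}$ for $i\neq k$, and
\begin{equation}\label{eq::exchange}
 x_{k;t}\,x_{k;t'}=M_++M_-,\qquad\text{where }
 M_\pm=\prod_{i=1}^{2n}x_{i;t}^{[\pm b_{ik}^t]_+}.
\end{equation}

The \emph{cluster} at $t$ is the set $[t]=\{x_{1;t},\ldots,x_{n;t}\}$, and the
\emph{cluster variables} are the elements of these sets. A seed is determined,
up to relabelling, by its cluster \cite{GSV08}. The \emph{exchange graph} has
the clusters as vertices and the mutations as edges. Using other coefficients
would not change it, see \cite{Nak21}.

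\begin{theorem}[\cite{FZ02}, {\cite[Proposition 11.2]{FZ03}}, \cite{LS15},
{\cite[Theorem 4.10]{GHKK18}}]\label{theo::pos}
For any $t$, every cluster variable is a Laurent polynomial in $\bx_t$ with
non-negative integer coefficients, in which the frozen variables occur with
non-negative exponents.
\end{theorem}

\subsubsection{$Y$-variables}
Starting from indeterminates $y_j=y_{j;t_0}$, for $1\leq j\leq n$, one defines
rational functions $y_{j;t}$ by the following rule, where $t'=\mu_k(t)$:
\begin{equation}\label{eq::Y}
 y_{k;t'}=y_{k;t}^{-1},\qquad
 y_{j;t'}=y_{j;t}\,y_{k;t}^{[b^t_{kj}]_+}(1+y_{k;t})^{-b^t_{kj}}\quad(j\neq k).
\end{equation}
The monomials $\hat y_{j;t}=\prod_{i=1}^{2n}x_{i;t}^{b^t_{ij}}$ obey the same
rule \cite[Proposition 3.9]{FZ07}. The inverses $y_{j;t}^{-1}$ obey the rule
associated with $-B$.

\subsubsection{$\bg$-vectors, $\bc$-vectors and $F$-polynomials}
Let $F_z$ and $\bg_z$ be the $F$-polynomial and the $\bg$-vector of a cluster
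variable $z$, and let $\bc_{k;t}$ be the lower half of the $k$-th column of
$(b^t_{ij})$. By \cite[Corollary 6.3 and Proposition 3.13]{FZ07}, we have
\begin{equation}\label{eq::sep}
 z=\bx_{t_0}^{\bg_z}\,F_z(\hat y_{1;t_0},\ldots,\hat y_{n;t_0})
 \quad\text{and}\quad
 y_{k;t}=y^{\bc_{k;t}}\prod_{i=1}^nF_{x_{i;t}}(y)^{b^t_{ik}}.
\end{equation}
Each $F_z$ has constant term $1$, and each $\bc_{k;t}$ is non-zero with entries
all $\geq0$ or all $\leq0$ (see \cite{DWZ10}, \cite{Nag13}, \cite{Pla11}, and
\cite{GHKK18} in general). The mutation of $t$ at $k$ is \emph{green}, of sign
$+1$, in the first case, and \emph{red}, of sign $-1$, in the second. A
sequence of mutations starting at $t_0$ is \emph{green} if all its steps are. It
is \emph{reddening} if the matrix of $\bc$-vectors at its endpoint is the
opposite of a permutation matrix.

\subsection{Positive points}
Let $\cA_+=\bR_{>0}^{2n}$, with coordinates $\bx_{t_0}$, and let
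$\cX_+=\bR_{>0}^n$, with coordinates $y_1,\ldots,y_n$. Since mutations are
subtraction-free involutions, each $t$ provides global coordinates
$(\log x_{i;t})$ on $\cA_+$ and $(\log y_{j;t})$ on $\cX_+$, with values in the
whole of $\bR^{2n}$ and $\bR^n$. Let $p:\cA_+\to\cX_+$ be the surjection such
that $y_{j;t}\circ p=\hat y_{j;t}$ for all $j$ and $t$.

\subsection{The Rogers dilogarithm}
For $y>0$, put
\[
 H(y)=\log(1+y)-\frac{y}{1+y}\log y\qquad\text{and}\qquad
 \cL(y)=\int_0^yH(s)\,\frac{ds}{s}.
\]
The number $H(y)=H(y^{-1})$ is the entropy of the distribution
$(\frac{y}{1+y},\frac1{1+y})$, so it is positive. If $L$ denotes the Rogers
dilogarithm, then $\cL(y)=2L(\frac y{1+y})$. The function $\cL$ increases
strictly from $0$ to $\pi^2/3$, and
\begin{equation}\label{eq::euler}
 \cL(y)+\cL(y^{-1})=\pi^2/3 .
\end{equation}

%==========================================================================
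\section{The entropy of a cluster variable}

\subsection{Entropy and Euler vector fields}\label{sect::euler}
Let $z$ be a cluster variable or a frozen variable, and let $t\in\bT_n$. Using
Theorem \ref{theo::pos}, write $z=m_1+\ldots+m_N$, where the $m_r$ are Laurent
monomials in $\bx_t$ with coefficient $1$, repetitions being allowed. At each
point of $\cA_+$, the numbers $m_r/z$ are positive and add up to $1$.

\begin{definition}
The \emph{entropy of $z$ in the seed $t$} is the function on $\cA_+$ given by
\[
 S_t(z)=-\sum_{r=1}^N\frac{m_r}{z}\log\frac{m_r}{z}.
\]
\end{definition}

\begin{lemma}\label{lemm::positive}
Let $z$ be a cluster variable. If $z\in[t]$, then $S_t(z)=0$. Otherwise,
$S_t(z)$ is strictly positive at every point.
\end{lemma}
\begin{proof}
The entropy is zero if $N=1$ and strictly positive if $N\geq2$. So we must show
that $N=1$ forces $z\in[t]$.

First, suppose that a cluster variable is a Laurent monomial $\bx_s^{a}$ in some
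extended cluster $\bx_s$. We claim that all the $a_i$ are non-negative. For
frozen $i$, this is part of Theorem \ref{theo::pos}. For $k\leq n$, the
expression of this variable in $\mu_k(s)$ is a Laurent monomial times
$(M_++M_-)^{a_k}$. The $k$-th column of $(b^s_{ij})$ is non-zero, so
$M_+\neq M_-$, and $M_++M_-$ is not invertible in the ring of Laurent
polynomials. Hence $a_k\geq0$.

Now let $z=\bx_t^a$, so that $a\geq0$, and choose $t'$ such that $z\in[t']$. Any
$x_{i;t}$ with $a_i>0$ divides the unit $z$ in $\bZ[\bx_{t'}^{\pm1}]$. It is
therefore a Laurent monomial in $\bx_{t'}$. This monomial is not constant, and
its exponents are non-negative by the claim. Since $z$ has total degree $1$ in
$\bx_{t'}$, we get that $z=x_{i;t}$ for some $i$. As $z$ is not frozen, it lies
in $[t]$.
\end{proof}

Let $\partial_{i;t}=\partial/\partial\log x_{i;t}$ be the coordinate vector
fields on $\cA_+$ associated with $t$. The \emph{Euler vector field} of $t$ is
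\[
 \be_t=\sum_{i=1}^{2n}(\log x_{i;t})\,\partial_{i;t}.
\]

\begin{lemma}\label{lemm::euler}
\begin{enumerate}
 \item We have $S_t(z)=\log z-\be_t(\log z)$.
 \item If $t'=\mu_k(t)$, then $\be_t-\be_{t'}=H(\hat y_{k;t})\,\partial_{k;t}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a Laurent monomial $m$ in $\bx_t$, we have $\be_t(m)=m\log m$. Thus
\[
 \be_t(\log z)=\sum_r\frac{m_r}{z}\log m_r=\log z-S_t(z),
\]
which is (1). It follows that
$(\be_t-\be_{t'})(\log x_{i;t})=S_{t'}(x_{i;t})$. This vanishes if $i\neq k$. If
$i=k$, then by \eqref{eq::exchange} the variable $x_{k;t}$ is the sum of two
monomials in $\bx_{t'}$ whose ratio is $M_+/M_-=\hat y_{k;t}$. Its entropy is
thus $H(\hat y_{k;t})$.
\end{proof}

\subsection{Passage to the $Y$-variables}
Let $\cV$ be the bundle of tangent vectors of $\cA_+$ which annihilate the
frozen variables. For each $t$, it has the basis
$\partial_{1;t},\ldots,\partial_{n;t}$.

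\begin{lemma}\label{lemm::iota}
The isomorphism $\iota:\cV\to p^*T^*\cX_+$ which sends $\partial_{j;t}$ to
$d_j^{-1}\,d\log y_{j;t}$ does not depend on $t$.
\end{lemma}
\begin{proof}
Let $t'=\mu_k(t)$, write $b_{ij}=b^t_{ij}$, and put
$q=\hat y_{k;t}/(1+\hat y_{k;t})$. Differentiating \eqref{eq::exchange} gives
$\partial_{k;t'}=-\partial_{k;t}$ and, for $j\neq k$,
\begin{equation}\label{eq::frame}
 \partial_{j;t'}=\partial_{j;t}
 +\big(q[b_{jk}]_++(1-q)[-b_{jk}]_+\big)\,\partial_{k;t}.
\end{equation}
Differentiating \eqref{eq::Y} gives $d\log y_{k;t'}=-d\log y_{k;t}$ and, for
$j\neq k$,
\[
 d\log y_{j;t'}=d\log y_{j;t}
 +\big(q[-b_{kj}]_++(1-q)[b_{kj}]_+\big)\,d\log y_{k;t}.
\]
Since $d_j^{-1}[\mp b_{kj}]_+=d_k^{-1}[\pm b_{jk}]_+$, the two bases are
transformed by the same matrix.
\end{proof}

For a cluster variable $z=x_{i;t}$, define a vector field on $\cX_+$ by
\[
 \xi_z=d_i\,\frac{\partial}{\partial\log y_{i;t}} .
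\]
The equality
\begin{equation}\label{eq::pairing}
 \langle\iota(v),\xi_z\rangle=v(\log z)
\end{equation}
is clear for $v=\partial_{j;t}$, so it holds for all $v$ in $\cV$. In
particular, $\xi_z$ depends only on $z$, and not on the pair $(i,t)$.

\subsection{The entropy formula}
Let $t=s_0,s_1,\ldots,s_\ell=t'$ be a path in $\bT_n$, with
$s_r=\mu_{k_r}(s_{r-1})$. Consider the exact $1$-form on $\cX_+$ given by
\[
 \alpha_{t,t'}=\sum_{r=1}^{\ell}\frac1{d_{k_r}}\,d\cL(y_{k_r;s_{r-1}}).
\]
By \eqref{eq::euler}, it does not depend on the path, and
$\alpha_{t,t'}+\alpha_{t',t''}=\alpha_{t,t''}$. We write $\alpha_t$ for
$\alpha_{t_0,t}$.

\begin{theorem}\label{theo::entropy}
The entropies $S_t(z)$ factor through $p$. As functions on $\cX_+$, they satisfy
\[
 \langle\alpha_{t,t'},\xi_z\rangle=S_{t'}(z)-S_t(z)
\]
for all $t,t'$ and every cluster variable $z$.
\end{theorem}
\begin{proof}
Since $d\cL(y)=H(y)\,d\log y$, Lemmas \ref{lemm::euler}(2) and \ref{lemm::iota}
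show that $\be_t-\be_{t'}$ lies in $\cV$ and is sent by $\iota$ to
$\alpha_{t,t'}$. By \eqref{eq::pairing} and Lemma \ref{lemm::euler}(1), we get
\[
 \langle\alpha_{t,t'},\xi_z\rangle\circ p=(\be_t-\be_{t'})(\log z)
 =S_{t'}(z)-S_t(z).
\]
Choosing $t$ such that $z\in[t]$, we see that $S_{t'}(z)$ factors through $p$.
\end{proof}

%==========================================================================
\section{Application to cluster complexes}

\subsection{Generalized associahedra}
Fix a point $y$ of $\cX_+$. In this subsection, all functions, forms and vector
fields are evaluated at $y$. Define a closed convex subset of $T^*_y\cX_+$ by
\[
 \cP(y)=\big\{\alpha\ \big|\ \langle\alpha,\xi_z\rangle+S_{t_0}(z)\geq0
 \text{ for every cluster variable }z\big\}.
\]
Let $C_t$ be the simplicial cone spanned by
$d\log y_{1;t},\ldots,d\log y_{n;t}$.

\begin{theorem}\label{theo::poly}
Let $B$ be any skew-symmetrizable matrix and $y$ any point of $\cX_+$.
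\begin{enumerate}
 \item The point $\alpha_t$ lies in $\cP(y)$, and the inequality of $z$ is an
 equality at $\alpha_t$ if and only if $z\in[t]$. Moreover,
 $\alpha_t=\alpha_{t'}$ if and only if $[t]=[t']$.
 \item The point $\alpha_t$ is a simple vertex: in a neighbourhood of it,
 $\cP(y)$ coincides with $\alpha_t+C_t$. In particular, every cluster variable
 defines a facet.
 \item The edges of $\cP(y)$ at $\alpha_t$ are the $n$ segments
 $[\alpha_t,\alpha_{\mu_k(t)}]$.
 \item We have $\cP(y)=\bigcap_t(\alpha_t+C_t)$. Hence $\cP(y)$ depends only on
 the $Y$-variables, and changing the base vertex only translates it.
 \item In finite type, $\cP(y)$ is a simple polytope whose graph is the exchange
 graph.
\end{enumerate}
\end{theorem}
\begin{proof}
By Theorem \ref{theo::entropy}, we have
$\langle\alpha_t,\xi_z\rangle+S_{t_0}(z)=S_t(z)$. The first sentence of (1) thus
follows from Lemma \ref{lemm::positive}. The $\xi_z$ with $z\in[t]$ form a
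basis, so $\alpha_t$ is the only point at which their inequalities are all
equalities. This gives the second sentence.

The inequalities of the variables of $[t]$ can be written
$\langle\alpha-\alpha_t,\xi_z\rangle\geq0$, so together they define the set
$\alpha_t+C_t$. This proves (4).

Next, we have
\[
 \alpha_{\mu_k(t)}-\alpha_t=d_k^{-1}H(y_{k;t})\,d\log y_{k;t},
\]
which is a strictly positive multiple of the $k$-th generator of $C_t$. The
simplex with vertices $\alpha_t,\alpha_{\mu_1(t)},\ldots,\alpha_{\mu_n(t)}$ is
therefore a neighbourhood of $\alpha_t$ in $\alpha_t+C_t$. By convexity, it is
contained in $\cP(y)$, which is itself contained in $\alpha_t+C_t$. This proves
(2).

By (2), there are $n$ edges at $\alpha_t$. The $k$-th one is the intersection of
$\cP(y)$ with the line through $\alpha_t$ and $\alpha_{\mu_k(t)}$. Both points
are vertices, so they are its endpoints. This proves (3).

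In finite type, $\cP(y)$ is a polyhedron with a vertex, so its graph of vertices
and bounded edges is connected. By (3), its vertices are exactly the $\alpha_t$,
and it has no unbounded edge. It is thus a polytope, and (5) follows.
\end{proof}

\subsection{Cluster monomials are determined by their mean exponent}
A \emph{lamination} is a family $\ba=(a_z)$ of non-negative real numbers,
indexed by the cluster variables, whose support is contained in a cluster. Those
with integer entries are the exponents of the cluster monomials. We put
$\xi_\ba=\sum a_z\xi_z$ and $S_t(\ba)=\sum a_zS_t(z)$. By Lemma
\ref{lemm::positive}, the function $S_t(\ba)$ is zero if $\ba$ is supported in
$[t]$, and it is everywhere strictly positive otherwise.

The \emph{mean $\bg$-vector} of a cluster variable $z$ at $y$ is
\[
 \bg_z(y)=\bg_z+B\cdot\Big(y_j\frac{\partial\log F_z}{\partial y_j}(y)\Big)_{1\leq j\leq n},
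\]
and we put $\bg_\ba(y)=\sum a_z\bg_z(y)$. By \eqref{eq::sep}, the $k$-th entry
of $\bg_z(y)$ is $\partial_{k;t_0}\log z$, which is the mean of the exponent of
$x_{k;t_0}$ in the Laurent expansion of $z$. It tends to the $k$-th entry of
$\bg_z$ as $y$ tends to $0$.

\begin{corollary}\label{coro::mean}
Let $y$ be any point of $\cX_+$.
\begin{enumerate}
 \item The mean $\bg$-vectors of the variables of a cluster form a matrix of
 determinant $\pm1$.
 \item Different laminations, and in particular different cluster monomials,
 have different mean $\bg$-vectors.
\end{enumerate}
Hence the cones spanned by the mean $\bg$-vectors of the clusters, together with
their faces, form a simplicial fan which realizes the cluster complex.
\end{corollary}
\begin{proof}
The matrix in (1) is the change of basis between $(\partial_{j;t_0})$ and
$(\partial_{j;t})$. By \eqref{eq::frame}, it is a product of matrices of
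determinant $-1$.

By \eqref{eq::pairing}, the vector $\bg_\ba(y)$ is the list of coordinates of
$\xi_\ba(y)$ in the basis $(d_k\,\partial/\partial\log y_k)$. Suppose that
$\xi_\ba(y)=\xi_{\ba'}(y)$, with $\ba$ supported in $[t]$ and $\ba'$ in $[t']$.
Pairing with $\alpha_{t,t'}$ and using Theorem \ref{theo::entropy}, we get
$S_{t'}(\ba)=-S_t(\ba')$ at $y$. So both sides vanish, and $\ba'$ is supported
in $[t]$. Then $\ba=\ba'$ by (1).
\end{proof}

\begin{remark}
Let $B$ be skew-symmetric, and let $M$ be a reachable rigid object of the
cluster category of a non-degenerate quiver with potential. By
\cite[Section 3]{Pla11}, the $\bg$-vector of $M$ is its index, and the
coefficients of its $F$-polynomial are the Euler characteristics $\chi_e$ of the
quiver Grassmannians of the associated module. Corollary \ref{coro::mean} says
that, for any positive $y$, such an object is determined by
\[
 \mathrm{ind}\,M+B\cdot\frac{\sum_e\chi_e\,y^e\,e}{\sum_e\chi_e\,y^e}.
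\]
\end{remark}

\begin{example}
Let $b_{12}=-b_{21}=1$, $d_1=d_2=1$ and $y=(1,1)$. The five cluster variables
have mean $\bg$-vectors $(1,0)$, $(0,1)$, $(-1,\frac12)$, $(-\frac23,-\frac23)$,
$(\frac12,-1)$, and entropies $0$, $0$, $\log2$, $\log3$, $\log2$. The set
$\cP(y)$ is the pentagon with vertices $(0,0)$, $(\log2,0)$, $(u,v)$, $(v,u)$,
$(0,\log2)$, where $u=\frac12\log3+\frac23\log2$ and $v=\log3-\frac23\log2$.
\end{example}

Entropy also orients the exchange graph towards any given cluster.

\begin{corollary}\label{coro::descent}
Fix $y\in\cX_+$ and a lamination $\ba$. If $\ba$ is not supported in $[t]$, then
$S_{\mu_k(t)}(\ba)<S_t(\ba)$ at $y$ for some $k$. The indices $k$ with this
property are those for which $\sum_za_z\,\partial_{k;t}\log z$ is negative.
\end{corollary}
\begin{proof}
By Lemma \ref{lemm::euler}, we have
$S_{\mu_k(t)}(\ba)-S_t(\ba)=H(y_{k;t})\sum_za_z\,\partial_{k;t}\log z$. Suppose
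that all these numbers are non-negative. Then, by \eqref{eq::pairing},
$\xi_\ba(y)$ is a non-negative combination of the $\xi_z(y)$ with $z\in[t]$. By
Corollary \ref{coro::mean}, $\ba$ is supported in $[t]$.
\end{proof}

\subsection{Earthquakes}
The \emph{earthquake} along a lamination $\ba$ is the time-one flow
$E_\ba:\cX_+\to\cX_+$ of $\xi_\ba$. If $\ba$ is supported in $[t]$, then $E_\ba$
multiplies each $y_{i;t}$ by $\exp(d_ia_{x_{i;t}})$. Up to the factors $d_i$,
this is the cluster earthquake map of \cite{AIK24}. For each $t$, let $L_t$ be a
primitive of $\alpha_t$.

\begin{theorem}\label{theo::quake}
Let $y$ and $y'$ be two points of $\cX_+$.
\begin{enumerate}
 \item There is at most one lamination $\ba$ such that $y'=E_\ba(y)$.
 \item There is such a lamination supported in $[t]$ if and only if $t$
 minimizes the function $s\mapsto L_s(y')-L_s(y)$ on $\bT_n$.
\end{enumerate}
\end{theorem}
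\begin{proof}
Put $\Psi(s)=L_s(y')-L_s(y)$. Suppose that $y'=E_\ba(y)$, with $\ba$ supported
in $[t]$. Integrating Theorem \ref{theo::entropy} along the flow, we get
\[
 \Psi(s)-\Psi(t)=\int_0^1S_s(\ba)\big(E_{\tau\ba}(y)\big)\,d\tau .
\]
This is non-negative, and it vanishes exactly when $\ba$ is supported in $[s]$.
So $t$ minimizes $\Psi$.

If also $y'=E_{\ba'}(y)$, with $\ba'$ supported in $[t']$, then $t'$ minimizes
$\Psi$ as well. Hence $\ba$ is supported in $[t']$. Reading the coordinates
$y_{i;t'}$ then gives $\ba=\ba'$, which proves (1).

Conversely, let $t$ minimize $\Psi$. For each $k$, we have
\[
 0\leq\Psi(\mu_k(t))-\Psi(t)
 =d_k^{-1}\big(\cL(y_{k;t}(y'))-\cL(y_{k;t}(y))\big).
\]
Since $\cL$ is strictly increasing, $y_{k;t}(y')\geq y_{k;t}(y)$ for all $k$.
This means that $y'=E_\ba(y)$ for some $\ba$ supported in $[t]$.
\end{proof}

\begin{remark}
By Theorem \ref{theo::poly}(1), $\Psi(s)$ depends only on the cluster $[s]$. In
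finite type, the minimum is therefore attained, and $\ba\mapsto E_\ba(y)$ is
bijective. This recovers the bijectivity in the earthquake theorem of
\cite{AIK24}.
\end{remark}

%==========================================================================
\section{Link with dilogarithm identities}

\subsection{The dilogarithm inequality}
Consider a sequence of mutations $t_0,t_1,\ldots,t_\ell=t$ in the directions
$k_1,\ldots,k_\ell$. Let $\eps_r$ be the sign of the $r$-th step, and put
$Y_r=y_{k_r;t_{r-1}}$. From now on, we normalize the primitive of $\alpha_t$ as
\[
 L_t=\sum_{r=1}^\ell\frac{\eps_r}{d_{k_r}}\,\cL\big(Y_r^{\eps_r}\big).
\]
It is indeed a primitive, by \eqref{eq::euler}. By \eqref{eq::sep}, each
$Y_r^{\eps_r}$ tends to $0$ when all of $y_1,\ldots,y_n$ do, and so does $L_t$.
In particular, $L_t$ depends only on the cluster $[t]$.

\begin{theorem}\label{theo::dilog}
For every sequence of mutations and every $y\in\cX_+$, we have
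\[
 L_t(y)=\sum_{i=1}^n\frac1{d_i}\int_0^\infty
 S_t(x_{i;t_0})(e^{-\tau}y)\,d\tau\ \geq\ 0 .
\]
The function $L_t$ is non-decreasing in each $y_i$, and the following conditions
are equivalent:
\begin{enumerate}
 \item $[t]=[t_0]$;
 \item $L_t$ vanishes identically;
 \item $L_t$ vanishes at one point of $\cX_+$;
 \item $dL_t$ vanishes at one point of $\cX_+$.
\end{enumerate}
\end{theorem}
\begin{proof}
Theorem \ref{theo::entropy}, applied to $z=x_{i;t_0}$, gives
\[
 \frac{\partial L_t}{\partial\log y_i}=\frac1{d_i}\,S_t(x_{i;t_0})\geq0 .
\]
The integral formula follows, since $L_t(e^{-\tau}y)$ tends to $0$. By Lemma
\ref{lemm::positive}, the functions $S_t(x_{i;t_0})$ all vanish identically if
$[t]=[t_0]$. Otherwise, one of them is everywhere strictly positive. This gives
the equivalences.
\end{proof}

The implication from (1) to (2) is the identity of \cite{Nak11}. We now let $y$
tend to infinity. Denote by $\eps_r^{op}$ the sign of the $r$-th step when the
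same sequence of mutations is applied to $-B$, and put
\[
 N(t)=\sum_{r=1}^\ell\frac{\eps_r+\eps_r^{op}}{2\,d_{k_r}} .
\]
For a quiver, with all $d_i$ equal to $1$, this is the number of steps which are
green for both $B$ and $-B$, minus the number of steps which are red for both.

\begin{corollary}\label{coro::colours}
We have $\sup_yL_t(y)=\frac{\pi^2}3N(t)$. Consequently, $N(t)$ depends only on
the cluster $[t]$, it is non-negative, and it vanishes if and only if
$[t]=[t_0]$.
\end{corollary}
\begin{proof}
By monotonicity, the supremum is the limit of $L_t$ as all the $y_i$ tend to
infinity. Applying \eqref{eq::sep} to $-B$ and to the variables $y_i^{-1}$, we
see that $Y_r^{\eps_r^{op}}$ then tends to infinity. So
$\eps_r\cL(Y_r^{\eps_r})$ tends to $\eps_r\pi^2/3$ if $\eps_r=\eps_r^{op}$, and
to $0$ otherwise. This gives the formula, and the rest follows from Theorem
\ref{theo::dilog}.
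\end{proof}

For instance, around the pentagon of type $A_2$, the two sequences of signs are
$(+,+,-,-,-)$ and $(+,+,+,-,-)$. The successive values of $N$ are $1,2,2,1,0$.

\subsection{Reddening sequences}
A reddening sequence provides an upper bound which is uniform in $t$.

\begin{theorem}\label{theo::red}
Suppose that there is a reddening sequence, with endpoint $t_\infty$. Then
\[
 0\leq L_t\leq L_{t_\infty}\leq\frac{\pi^2}3N(t_\infty)
\]
for all $t$. In particular, along any green sequence, finite or infinite, and at
any point of $\cX_+$, we have
\[
 \sum_r\frac1{d_{k_r}}\,\cL(Y_r)\leq\frac{\pi^2}3N(t_\infty).
\]
\end{theorem}
\begin{proof}
Only the inequality $L_t\leq L_{t_\infty}$ remains to be proved. Let $\ba$ be
the lamination equal to $1$ on $[t_\infty]$. By Theorem \ref{theo::entropy}, we
have
\[
 \xi_\ba(L_{t_\infty}-L_t)=-S_t(\ba)\leq0 .
\]
So $L_{t_\infty}-L_t$ is non-increasing along the curve
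$\tau\mapsto E_{\tau\ba}(y)$. It suffices to show that all the initial
coordinates $y_i$ tend to $0$ along this curve, because $L_{t_\infty}-L_t$ then
tends to $0$.

Write $\eta=(\log y_i)$ and $w=(\log y_{i;t_\infty})$. By \eqref{eq::sep}, we
have $w=-P\eta+\rho(\eta)$, where $P$ is a permutation matrix and $\rho$ is
continuous. Since $F$-polynomials have constant term $1$, there is a constant
$K$ such that $\|\rho(\eta)\|_\infty\leq1$ whenever all the $\eta_i$ are at most
$-K$. Let $w$ be a vector with all entries at least $K+1$. The map
$\eta\mapsto-P^{-1}(w-\rho(\eta))$ sends the cube
$\{\|\eta+P^{-1}w\|_\infty\leq1\}$ to itself, so it has a fixed point by
Brouwer's theorem. Hence the unique point of $\cX_+$ with coordinates $w$
satisfies $\|\eta+P^{-1}w\|_\infty\leq1$. Along our curve, all the entries of
$w$ tend to $+\infty$, so all those of $\eta$ tend to $-\infty$.
\end{proof}

Notice that, for a quiver, $N(t_\infty)$ can be computed from any one reddening
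sequence, and that it bounds from below the number of green steps of every
other. For the oriented triangle, the sequence $(1,2,3,1)$ is green for both
orientations and reddening, so $N(t_\infty)=4$.

\subsection{Signs of frozen rows}
Append an arbitrary row $a\in\bZ^n$ to $B$, and let $(a_{1;t},\ldots,a_{n;t})$
be the row obtained from it at $t$ by matrix mutation. If $a$ has non-negative
entries, then $a_{k;t}=\langle a,\bc_{k;t}\rangle$, so that $a_{k;t}\geq0$ at
every green step. For a general row, this fails only a bounded number of times.

\begin{corollary}\label{coro::sign}
Suppose that there is a reddening sequence. For any row $a$ and any green
sequence, finite or infinite, we have
\[
 \sum_{r\,:\,a_{k_r;t_{r-1}}<0}\frac1{d_{k_r}}\leq N(t_\infty).
\]
For a quiver, the number of steps at which the entry of the row in the mutated
column is negative is thus at most the length of a shortest reddening sequence.
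\end{corollary}
\begin{proof}
We may assume that the sequence is finite. Evaluate the $Y$-variables at
$y=(u^{a_1},\ldots,u^{a_n})$, and let $u$ tend to $0$. The mutation rule for the
extra row is the rule \eqref{eq::Y} read in the tropical semifield. By
induction, $y_{k;t}$ is equivalent to a positive constant times $u^{a_{k;t}}$.
So $\cL(Y_r)$ tends to $\pi^2/3$ whenever $a_{k_r;t_{r-1}}<0$. All the other
terms of the sum in Theorem \ref{theo::red} are non-negative, and the result
follows.
\end{proof}

%==========================================================================
{\footnotesize
\begin{thebibliography}{GHKK18}

\bibitem[AIK24]{AIK24} T.~Asaka, T.~Ishibashi and S.~Kano, \emph{Earthquake
theorem for cluster algebras of finite type}, Int. Math. Res. Not. (2024).

\bibitem[BFZ05]{BFZ05} A.~Berenstein, S.~Fomin and A.~Zelevinsky, \emph{Cluster
algebras III: Upper bounds and double Bruhat cells}, Duke Math. J. 126 (2005).

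\bibitem[Cat88]{Cat88} J.-L.~Cathelineau, \emph{Sur l'homologie de $SL_2$ \`a
coefficients dans l'action adjointe}, Math. Scand. 63 (1988).

\bibitem[CFZ02]{CFZ02} F.~Chapoton, S.~Fomin and A.~Zelevinsky, \emph{Polytopal
realizations of generalized associahedra}, Canad. Math. Bull. 45 (2002).

\bibitem[DWZ10]{DWZ10} H.~Derksen, J.~Weyman and A.~Zelevinsky, \emph{Quivers
with potentials and their representations II}, J. Amer. Math. Soc. 23 (2010).

\bibitem[Fei23]{Fei23} J.~Fei, \emph{Tropical $F$-polynomials and general
presentations}, J. Lond. Math. Soc. 107 (2023); arXiv:1911.10513.

\bibitem[FG09]{FG09} V.~Fock and A.~Goncharov, \emph{Cluster ensembles,
quantization and the dilogarithm}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009).

\bibitem[FZ02]{FZ02} S.~Fomin and A.~Zelevinsky, \emph{Cluster algebras I:
Foundations}, J. Amer. Math. Soc. 15 (2002).

\bibitem[FZ03]{FZ03} S.~Fomin and A.~Zelevinsky, \emph{Cluster algebras II:
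Finite type classification}, Invent. Math. 154 (2003).

\bibitem[FZ07]{FZ07} S.~Fomin and A.~Zelevinsky, \emph{Cluster algebras IV:
Coefficients}, Compos. Math. 143 (2007).

\bibitem[GN22]{GN22} M.~Gekhtman and T.~Nakanishi, \emph{Asymptotic sign
coherence conjecture}, Exp. Math. 31 (2022).

\bibitem[GNR17]{GNR17} M.~Gekhtman, T.~Nakanishi and D.~Rupel, \emph{Hamiltonian
and Lagrangian formalisms of mutations in cluster algebras and application to
dilogarithm identities}, J. Integrable Syst. 2 (2017).

\bibitem[GSV08]{GSV08} M.~Gekhtman, M.~Shapiro and A.~Vainshtein, \emph{On the
properties of the exchange graph of a cluster algebra}, Math. Res. Lett. 15
(2008).

\bibitem[GHKK18]{GHKK18} M.~Gross, P.~Hacking, S.~Keel and M.~Kontsevich,
\emph{Canonical bases for cluster algebras}, J. Amer. Math. Soc. 31 (2018).

\bibitem[HPS18]{HPS18} C.~Hohlweg, V.~Pilaud and S.~Stella, \emph{Polytopal
realizations of finite type $\bg$-vector fans}, Adv. Math. 328 (2018).

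\bibitem[Hub11]{Hub11} A.~Hubery, \emph{The cluster complex of an hereditary
artin algebra}, Algebr. Represent. Theory 14 (2011); arXiv:0812.1475.

\bibitem[LS15]{LS15} K.~Lee and R.~Schiffler, \emph{Positivity for cluster
algebras}, Ann. of Math. 182 (2015).

\bibitem[Nag13]{Nag13} K.~Nagao, \emph{Donaldson--Thomas theory and cluster
algebras}, Duke Math. J. 162 (2013).

\bibitem[Nak11]{Nak11} T.~Nakanishi, \emph{Periodicities in cluster algebras and
dilogarithm identities}, in: Representations of algebras and related topics,
Eur. Math. Soc., 2011.

\bibitem[Nak21]{Nak21} T.~Nakanishi, \emph{Synchronicity phenomenon in cluster
patterns}, J. Lond. Math. Soc. 103 (2021).

\bibitem[PPPP23]{PPPP23} A.~Padrol, Y.~Palu, V.~Pilaud and P.-G.~Plamondon,
\emph{Associahedra for finite-type cluster algebras and minimal relations
between $\bg$-vectors}, Proc. Lond. Math. Soc. 127 (2023).

\bibitem[Pla11]{Pla11} P.-G.~Plamondon, \emph{Cluster algebras via cluster
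categories with infinite-dimensional morphism spaces}, Compos. Math. 147 (2011);
arXiv:1004.0830.

\bibitem[Thu86a]{Thu86a} W.~Thurston, \emph{Earthquakes in two-dimensional
hyperbolic geometry}, in: Low-dimensional topology and Kleinian groups, London
Math. Soc. Lecture Note Ser. 112, 1986.

\bibitem[Thu86b]{Thu86b} W.~Thurston, \emph{Minimal stretch maps between
hyperbolic surfaces}, preprint (1986), arXiv:math/9801039.

\end{thebibliography}
}

\end{document}
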